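# The Bound State of the $\Phi^4_3$ Model in Its Broken Phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caselle, Hasenbusch, Provero and Zarembo (2000) predicted that the broken phase of the $\Phi^4_3$ quantum field theory has exactly one two-particle bound state, with a binding energy that is exponentially small in the coupling. We prove this at weak coupling, without ultraviolet or volume cut-off. The mass spectrum below the two-particle threshold is $\{0,m,m_b\}$, and $2m-m_b$ has the predicted exponent. The proof uses neither a cluster expansion nor a Bethe–Salpeter kernel. We obtain a semi-classical expansion on tori from the Langevin dynamics, propagate it to large volumes by a finite-size bootstrap, and then count the low-lying states by means of partition functions.

*Key words and phrases.* Constructive Quantum Field Theory, $\Phi^4_3$ Measure, Bound States, Stochastic Quantisation

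*2020 Mathematics Subject Classification.* Primary: 81T08. Secondary: 81S20, 60H17, 82B26

## 1 Introduction

The double-well $\Phi^4_3$ measure on $\mathbb R^3$ is formally

$$\mu(d\phi)\propto\exp\Big(-\frac1{\varepsilon^2}\int\Big(\frac12|\nabla\phi|^2+\frac14\big(\phi^2-\tfrac12\big)^2\Big)dx\Big)\prod_x d\phi(x).\tag{1.1}$$

For small $\varepsilon$ the symmetry $\phi\mapsto-\phi$ is broken [FSS76, CGW22]. Each phase should describe a relativistic theory in $2+1$ dimensions, with $\varepsilon^2$ in the role of Planck's constant. Perturbation theory around a well shows one particle, of mass $m\approx1$.

Simulations show a second particle slightly below $2m$ [CHP99]. In [CHPZ00] it was explained as a bound state of two elementary quanta. That paper predicts that exactly one such state exists, with binding energy proportional to $\exp(-\pi m/3\lambda)$, where $\lambda=\varepsilon^2/4$. This energy is smaller than every power of $\varepsilon$.

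**Rigorous Results on the Particle Spectrum.** In two space-time dimensions the weakly coupled theory is well understood. Isolated particles were constructed in [GJS74], and bound states were analysed through the Bethe–Salpeter equation in [SZ76, DE76, GJ79, Koc79]. The result closest to ours is due to Imbrie [Imb80]. Building on the expansion of [GJS76], he obtained an upper mass gap and a bound state for the double-well $\Phi^4_2$ model.

In three dimensions, a mass gap [FO76, MS76] and an isolated particle [Bur77] are known in the weakly coupled single-phase region. Dynamical treatments of the symmetric phase are given in [DHYZ25, Erg26]. We know of no proof of a bound state, or of an isolated particle, in the broken phase of $\Phi^4_3$.

### 1.1 Main Result and Discussion

Let $\mu_L$ be the renormalised version of (1.1) on the cubic torus of side $L\in\mathbb N$; see Section 1.2.

**Theorem 1.1 (Spectrum below the two-particle threshold).** *For all sufficiently small $\varepsilon>0$ the following hold.*

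1. *As $L\to\infty$, the measures $\mu_L$ converge to $\frac12(\mu^++\mu^-)$. The measures $\mu^\pm$ have magnetisation $\pm(2^{-1/2}+O(\varepsilon))$. They satisfy the Osterwalder–Schrader axioms, including Euclidean invariance and clustering.*
2. *There are $0<m<m_b<2m$ such that the mass operator $M$ of $\mu^\pm$ satisfies*
$$\operatorname{spec}(M)\cap[0,2m)=\{0,m,m_b\}.$$
*Both $m$ and $m_b$ have multiplicity one.*
3. *As $\varepsilon\to0$ we have $m\to1$ and*
$$\varepsilon^2\log(2m-m_b)\longrightarrow-\frac{4\pi}3 .$$

**Intuition for the Exponent.** At threshold, the contact, exchange and annihilation graphs contribute $-6\varepsilon^2$, $36\varepsilon^2$ and $-6\varepsilon^2$ to the scattering amplitude. Two slow particles therefore feel an attractive potential of integral $-3\varepsilon^2$. In the plane, such a potential has one bound state [Sim76], whose binding energy $B$ solves $\frac{3\varepsilon^2}{4\pi}\log\frac1B\approx1$.

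The state has radius $B^{-1/2}$. One must therefore control the theory at exponentially large distances and exclude all other states there.

**Strategy of Proof.** There are four steps.

1. Reversibility of the Langevin dynamics forces the field to lie near a well. Holomorphy of the solution map in the noise amplitude then gives an expansion to very high order on tori of side up to $\varepsilon^{-1/100}$. For fixed-order expansions in two dimensions, see [GST24].
2. A torus partition function is a trace in each direction, so its finite-size correction is squared when the torus is doubled. This *purity bootstrap* comes from the proof of the Haldane gap in [OAI26]. Grover [Gro26] has extended it to higher dimensions and to nearly degenerate ground states. We prove the version we need and verify its hypothesis uniformly in the lattice spacing.
3. Polynomial approximation converts these bounds into a count of eigenvalues. Since multiplicities are integers, the count identifies the one-particle band exactly.
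4. The next term of the same count shows that two-particle vectors exhaust the spectrum near $2m$. This is a rigorous use of the relation between pressure and density of states found in [BU37, DMB69]. It reduces the theorem to a weakly coupled two-body problem.

The input from singular stochastic PDEs consists of two statements, recalled in Appendix A. They appear in the literature for the unit torus, and we explain there how they apply to the tori used here.

**Future Directions.** We do not obtain the prefactor of the binding energy predicted in [CHPZ00]. Nor do we treat the bound states of three or more quanta discussed there.

**Organisation of this Article.** Sections 2–5 carry out the four steps in order. Part 1 of Theorem 1.1 is proved in Section 3.3, and Parts 2 and 3 in Section 5.3.

### 1.2 Notations, Conventions and Preliminaries

Constants $C,c>0$ do not depend on $\varepsilon$, the lattice spacing or the size of the torus.

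**The Lattice Model.** Let $a\in\{\frac12,\frac14,\dots\}$. We write $\Lambda=(L_0,L_1,L_2)$ for a torus with integer sides, each at least the constant $L_\flat$ of Proposition A.1. Put $V(s)=\frac14s^4+\frac\sigma2s^2-hs$ and

$$\mathcal S(\phi)=a^3\sum_{x\in\Lambda\cap a\mathbb Z^3}\Big(\frac12|\nabla_a\phi|^2+V(\phi)+\frac{\mathfrak c}2\phi^2\Big),\qquad \mathfrak c=-\frac{3\kappa_1\varepsilon^2}a+6\kappa_2\varepsilon^4\log\frac1a .$$

Here $\kappa_1$ is the Green's function of $-\Delta$ on $\mathbb Z^3$ at the origin, and $\kappa_2=(16\pi^2)^{-1}$. Let $Z_\Lambda=\int e^{-\mathcal S/\varepsilon^2}d\phi$, and let $\mu_{\Lambda,a}$ be the associated probability measure. The model (1.1) has $\sigma=-\frac12$ and $h=0$, and $\mu_L$ is its limit as $a\to0$ (Theorem A.2).

We write $X$ for the spatial mean of $\phi$, and $\|\cdot\|$ for the discrete $\mathcal C^{-3/5}$ norm of [HM18a].

**Scaling.** The substitution $\phi(x)=2^j\tilde\phi(2^jx)$ replaces $(\Lambda,a,\varepsilon,\sigma,h)$ by

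$$\big(2^j\Lambda,\ 2^ja,\ 2^{-j/2}\varepsilon,\ 4^{-j}(\sigma+6\kappa_2\varepsilon^4j\log2),\ 8^{-j}h\big).\tag{1.2}$$

It changes $\log Z_\Lambda$ by a multiple of $|\Lambda|$. We call (1.2) *level $j$*. The last level $J$ is defined by $2^Ja=\frac12$.

**Transfer Matrices.** For each direction $i$ we have $Z_\Lambda=\operatorname{Tr}T_{L_i}$. Here $T_\beta$ is the $(\beta/a)$-th power of a positive definite trace class operator, which depends on the other two sides.

Let $h=0$ and let $\Sigma$ be the flip $\phi\mapsto-\phi$. The partition function with antiperiodic boundary conditions in direction $i$ is $Z^{(i)}_\Lambda=\operatorname{Tr}(\Sigma T_{L_i})$. In each of the other two directions, it is again the trace of a power of a positive definite operator. We set $\tau_i=Z_\Lambda^{(i)}/Z_\Lambda>0$.

**Gaussian Domination.** By [FSS76], for every $V$ and every $f$ of mean zero,

$$\mathbb E\,e^{\phi(f)}\le\exp\big(\tfrac12\varepsilon^2\langle f,(-\Delta_a)^{-1}f\rangle\big).\tag{1.3}$$

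**Polynomial Approximation.** We regard a function of the energy $E\ge0$ as a function of $u=e^{-E}\in[0,1]$. We use three classical facts [DL93].

- **(P1)** If $G\in C^r[0,1]$, some polynomial of degree at most $n$ is within $C_rn^{-r}\|G\|_{C^r}$ of $G$.
- **(P2)** The coefficients of a polynomial $Q$ of degree $n$ have absolute sum at most $C^n\sup_{[0,1]}|Q|$.
- **(P3)** For such $Q$, $\sup_{[0,b]}|Q'|\le2n^2b^{-1}\sup_{[0,b]}|Q|$.

## 2 Semi-Classical Expansion on Tori of Moderate Size

In this section the tori have bounded aspect ratio and $0\le h\le\bar h$. Constants may depend on both bounds.

Call $(\sigma,h)$ *admissible* if either $\sigma=-\frac12$, or $|\sigma|\le\frac12$ and $h\ge1$. Let $v$ be the largest zero of $V'$. For admissible parameters, $m_0^2:=V''(v)\ge1$. Set $\psi=(\phi-v)/\varepsilon$, and let $\mathbb E^+$ be the expectation under $\mu_{\Lambda,a}(\,\cdot\mid X>0)$.

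Let $F(\varepsilon,\psi)$ be a polynomial in $\varepsilon$ and in finitely many linear functionals of $\psi$. Constants may depend on its degree $d$, its coefficients, and the number and norms of the functionals.

For fixed $a$ and $\Lambda$, Laplace's method at $\phi\equiv v$ gives an asymptotic series $\mathbb E^+F\sim\sum_jc_j\varepsilon^j$. Its coefficients are the Feynman graphs with propagator $C_\Lambda=(m_0^2-\Delta_a)^{-1}$ and interaction

$$\varepsilon\Big(v\psi^3-\frac{3v\kappa_1}a\psi\Big)+\varepsilon^2\Big(\frac14\psi^4-\frac{3\kappa_1}{2a}\psi^2\Big)+O(\varepsilon^3).\tag{2.1}$$

**Proposition 2.1.** *Let $(\sigma,h)$ be admissible and $\varepsilon$ small. If $k\ge1$ and the sides of $\Lambda$ are all at most $\varepsilon^{-1/100}$, and also $k\le\varepsilon^{-1/100}$, then uniformly in $a$,*

$$\Big|\mathbb E^+F-\sum_{j<k}c_j\varepsilon^j\Big|\le C\varepsilon^{k/2}.$$

In particular $|c_j|\varepsilon^j\le C\varepsilon^{j/2}$ for $1\le j<k$. Cumulants therefore obey the same estimate with an extra factor $C^k$.

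We first locate the field. Fix $R\ge1$ such that $|V'(x)|\ge1$ whenever $|x|\ge R$, $|\sigma|\le\frac12$ and $0\le h\le\bar h$.

**Lemma 2.2.** *Let $|\sigma|\le\frac12$ and let $\varepsilon$ be small. On tori of any size,*

$$\mu_{\Lambda,a}(\|\phi-X\|>r)\le C|\Lambda|e^{-cr^2/\varepsilon^2}\qquad(r>0),\tag{2.2}$$
$$\mu_{\Lambda,a}(|X|\le2R,\ |V'(X)|>Cr)\le C|\Lambda|e^{-cr^2/\varepsilon^2}\qquad(0<r\le c),\tag{2.3}$$
$$\mu_{\Lambda,a}(|X|>r)\le C|\Lambda|e^{-cr/\varepsilon^2}\qquad(r\ge R).\tag{2.4}$$

*Proof.* By (1.3), the average of $\phi-X$ over a dyadic cube of side $\lambda\in[a,1]$ is sub-Gaussian with variance at most $C\varepsilon^2/\lambda$. The norm $\|\phi-X\|$ is at most a constant times the largest of these averages, in absolute value and weighted by $\lambda^{3/5}$. A union bound gives (2.2).

Let $\Psi$ be the time-one map of $\dot x=-V'(x)$. Let $(\phi_t)$ be the stationary solution of the Langevin equation (A.1). By Proposition A.1 and (2.2), the implication

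$$|X_0|\le3R\ \Longrightarrow\ |X_1-\Psi(X_0)|\le Cr$$

fails with probability at most $C|\Lambda|e^{-cr^2/\varepsilon^2}$. By reversibility, the same is true with $X_0$ and $X_1$ exchanged.

When both implications hold and $|X_0|\le2R$, we get $|\Psi^2(X_0)-X_0|\le Cr$. Along the flow, $V'$ keeps its sign and changes by a bounded factor in bounded time. Hence $|\Psi^2(x)-x|\ge c|V'(x)|$, and (2.3) follows.

Now apply (2.3) at level $j\le J$ with a small fixed $r$. This gives

$$\mu_{\Lambda,a}(2^jR\le|X|\le2^{j+1}R)\le C8^j|\Lambda|e^{-c2^j/\varepsilon^2}.$$

Larger values of $|X|$ are handled at level $J$, where the spacing is $\frac12$. In the variables of that level, $\mathcal S\ge|\Lambda|(X^4/8-C)+a^3\sum\phi^2$ and $Z_\Lambda\ge e^{-C|\Lambda|/\varepsilon^2}$. So $|X|>r$ has probability at most $e^{-r^4|\Lambda|/16\varepsilon^2}$ for $r\ge R$, provided $R$ was chosen large. Summing over the levels gives (2.4). ∎

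Call a quantity *negligible* if it is $O(\exp(-c\varepsilon^{-1/10}))$. Put $\rho=\varepsilon^{9/10}$.

**Lemma 2.3.** *In the setting of Proposition 2.1, $\mu_{\Lambda,a}(\|\phi-v\|>C\rho\mid X>0)$ is negligible.*

*Proof.* Since $h\ge0$, the event $X>0$ has probability at least $\frac12$. By Lemma 2.2, outside a negligible event $\|\phi-X\|\le\rho$ and $|V'(X)|\le C\rho$. This suffices when $h\ge1$. For $\sigma=-\frac12$ it remains to exclude $0<X\le C\rho$.

First let $h=0$. By Proposition A.1 and Cauchy's estimates, on $\{|X_0|\le C\rho\}$ and outside a negligible event,

$$X_1=e^{1/2}X_0+\varepsilon Y+O(\rho^2),\qquad \varepsilon Y=O(\rho).$$

Here $Y$ is a centred Gaussian, independent of $\phi_0$, with variance at least $2/|\Lambda|$.

Let $f(x)=\min(x^2,\varepsilon)$. When $X_0$ is near $\pm v$, so is $X_1$, and then $f(X_1)=f(X_0)$. Stationarity therefore gives

$$0=\mathbb E\big[f(X_1)-f(X_0)\big]\ge\Big(\frac{2\varepsilon^2}{|\Lambda|}-C\rho^3\Big)\mathbb P(|X_0|\le C\rho)-\text{negligible}.$$

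Since $|\Lambda|\le\varepsilon^{-3/100}$, the probability on the right is negligible.

For $h>0$, the law of $X$ given $X>0$ is tilted by an increasing function. This can only lower the probability of $X\le C\rho$. ∎

*Proof of Proposition 2.1.* Consider the time-one map of (A.1) with complex amplitude $z$ in place of $\varepsilon$. At $(z,\phi_0)=(0,v)$, its derivative in $\phi_0$ is $e^{\Delta_a-m_0^2}$, which has norm at most $e^{-1}$. By Proposition A.1 and Cauchy's estimates, there are $\delta_1,\delta_2>0$ such that, for $|z|\mathcal N\le\delta_2$, this map is a $\frac12$-contraction of the ball $\|\phi_0-v\|\le\delta_1$ into itself.

Let $Y_n(z)$ be the value at time $0$ of the solution started from $v$ at time $-n$. Let $\mathcal N_n$ be the largest of the $n$ variables $\mathcal N$ involved. The tail bound in Proposition A.1 gives

$$\|\mathcal N_n\|_{L^p}\le C\sqrt{p+\log(n|\Lambda|)}.\tag{2.5}$$

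Since $Y_n(0)=v$, the function $G_n(z)=F(z,(Y_n(z)-v)/z)$ is holomorphic on $|z|\le\delta_2/\mathcal N_n$. There it is bounded by $C\mathcal N_n^d$. Its Taylor coefficients $g_{n,j}$ satisfy

$$|g_{n,j}|\le(C\mathcal N_n)^{j+d},\qquad|g_{n+1,j}-g_{n,j}|\le2^{-n}(C\mathcal N_{n+1})^{j+d}.$$

Hence $c_j'=\lim_n\mathbb Eg_{n,j}$ exists and does not depend on $\varepsilon$. Fix $n=\lceil\varepsilon^{-1/10}\rceil$. By (2.5), $c'_j-\mathbb Eg_{n,j}$ is negligible for $j\le k$.

Start a second solution at time $-n$ from $\mu_{\Lambda,a}(\,\cdot\mid X>0)$. By Lemma 2.3, outside a negligible event it stays in the ball, ends within $C2^{-n}$ of $Y_n(\varepsilon)$, and $\varepsilon\mathcal N_n\le\delta_2/2$. Since $\mu_{\Lambda,a}$ is invariant and $X$ keeps its sign, the final law is $\mu_{\Lambda,a}(\,\cdot\mid X>0)$ up to a negligible error in total variation.

The exceptional events contribute negligibly, by Cauchy–Schwarz, Lemma 2.2 and (2.5). On their complement, the Taylor remainder of $G_n(\varepsilon)$ is at most $(C\mathcal N_n)^d(C\varepsilon\mathcal N_n)^k$. By (2.5) its mean is at most $C\varepsilon^{k/2}$. Negligible terms are smaller than this.

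This proves the estimate with $c'_j$ in place of $c_j$. Letting $\varepsilon\to0$ at fixed $a$ and $\Lambda$ shows that $c_j'=c_j$. ∎

## 3 Finite-Size Corrections Are Exponentially Small

### 3.1 Partition Functions

Let $Z^G_\Lambda(m_0)=\det(m_0^2-\Delta_a)^{-1/2}$.

**Proposition 3.1.** *Let $\sigma=-\frac12$ and $h=0$, and fix finitely many tori. There is $f=f(\varepsilon,a)$ such that, for each of them, as $(\varepsilon,a)\to0$,*

$$\log(Z_\Lambda/2)-\log Z^G_\Lambda(1)+f|\Lambda|\to0,\qquad\tau_i(\Lambda)\to0 .$$

The proof, like the passage to large volumes, rests on the following form of the bootstrap of [OAI26, Gro26].

Let $\mathsf n\in\{1,2\}$ be the number of phases, with $h=0$ if $\mathsf n=2$. Let $I$ be a set of two or three directions, and keep the remaining side, if any, fixed. We call the model *$(L,\eta)$-flat* if there is $f$ such that

$$\big|\log(Z_\Lambda/\mathsf n)+f|\Lambda|\big|\le\eta,\qquad\text{and, if }\mathsf n=2,\quad\tau_0,\tau_1,\tau_2\le\eta,\tag{3.1}$$

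whenever $L_i\in\{L,2L\}$ for all $i\in I$.

**Lemma 3.2.** *Suppose that the model is $(L,\eta)$-flat.*

*(a) If $\eta\le\eta_K$, then (3.1) holds with $C_K\eta$ for all integers $L_i\in[L,KL]$, $i\in I$.*

*(b) If $\eta$ is small, then the model is $(2L,C_*\eta^2)$-flat, where $C_*$ is universal.*

*Proof.* Multiply all partition functions by $e^{f|\Lambda|}$. Fix $i\in I$ and the other two sides.

A *sector* is the whole space if $\mathsf n=1$. If $\mathsf n=2$, it is the space of even or of odd functions, and the sector traces are $\frac12(Z\pm Z^{(i)})$.

Let $x_0\ge x_1\ge\dots$ be the eigenvalues of $T_L$ in a sector. Both $\sum x_j$ and $\sum x_j^2$ are $1+O(\eta)$. Since $x_0\ge\sum x_j^2/\sum x_j$,

$$x_0=1+O(\eta),\qquad\sum_{j\ge1}x_j=O(\eta).\tag{3.2}$$

So for $1\le s\le K$ the sector trace at $L_i=sL$ is $x_0^s+O(\eta^s)$.

For $j\ne i$, the inequality $\operatorname{Tr}T^s\le(\operatorname{Tr}T)^s$ gives $Z^{(j)}=O(\eta^s)$. Treating the directions of $I$ one after another proves (a).

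By (a), the argument above applies when the other sides in $I$ lie in $\{2L,4L\}$. It gives

$$\mathsf n^{-1}Z\big|_{L_i=4L}=\big(\mathsf n^{-1}Z\big|_{L_i=2L}\big)^2+O(\eta^2).$$

For $\mathsf n=2$ we used $\frac12(x^4+y^4)-\frac14(x^2+y^2)^2=\frac14(x^2-y^2)^2$. Thus $|\Lambda|^{-1}\log(Z_\Lambda/\mathsf n)$ takes the same value on all the doubled tori, up to $O(\eta^2/|\Lambda|)$. Finally $\tau_j=O(\eta^2)$, because $I$ contains some $i\ne j$ and $s\ge2$. ∎

*Proof of Proposition 3.1.* Let $\ell$ denote the shortest side. The lattice heat kernel satisfies $t^{-1}e^{-t/2}p_t(x)\le Ce^{-c|x|}$ for $|x|\ge1$. The method of images then gives

$$\big|\log Z^G_\Lambda(m_0)+f^G|\Lambda|\big|\le Cm_0^{-2}|\Lambda|e^{-c\ell},\qquad f^G=f^G(m_0,a).\tag{3.3}$$

**Step 1: Varying the field.** Let $Z^+_\Lambda=Z_\Lambda\,\mu_{\Lambda,a}(X>0)$. At $h=0$ this equals $Z_\Lambda/2$. For $h\ge1$ it equals $Z_\Lambda(1+o(1))$. Indeed, the probability of $X<0$ is $\mathbb E[e^{-2hX|\Lambda|/\varepsilon^2};X>0]$, and Lemma 2.3 applies.

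Apply Proposition 2.1 with $k=3$ to the spatial mean of $\psi$. The coefficients $c_0$ and $c_2$ vanish by parity. Using (2.1), we obtain

$$\partial_h\log Z^+_\Lambda=\frac{|\Lambda|}{\varepsilon^2}\mathbb E^+X=|\Lambda|\Big(\frac v{\varepsilon^2}-\frac{3v}{m_0^2}\Big(C_\Lambda(0)-\frac{\kappa_1}a\Big)+O(\varepsilon^{1/2})\Big).$$

Since $\partial_hv=m_0^{-2}$, we also have $\partial_h\log Z^G_\Lambda(m_0)=-3v|\Lambda|C_\Lambda(0)/m_0^2$.

Hence, across a bounded interval of admissible fields, $\log(Z_\Lambda^+/Z_\Lambda^G)$ changes by a multiple of $|\Lambda|$ plus $O(\varepsilon^{1/2}|\Lambda|)$. The multiple does not depend on $\Lambda$.

**Step 2: Descending from the lattice scale.** Take $\mathsf n=1$ and $I=\{0,1,2\}$. Fix a small $\eta_0\le1/(2C_*)$. Then fix $L$ so large that (3.3) is at most $\eta_0/8$ for sides in $\{L,2L\}$.

We claim that for small $\varepsilon$, every level $j\le J$, with its field set to $1$, is $(L,\eta_0)$-flat. At level $J$ the integrals have fixed dimension, and the claim follows from Laplace's method and (3.3).

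Suppose that the claim holds at level $j$. By Lemma 3.2(b), that level is $(2L,\eta_0/2)$-flat. By (1.2), level $j-1$ with field $8$ is then $(L,\eta_0/2)$-flat. Step 1 and (3.3) lower the field to $1$ at a cost of at most $\eta_0/2$. This proves the claim.

**Step 3: Removing the field.** Fix a large $j$, and let $a$ be so small that $J\ge j$. Iterating Lemma 3.2 at level $j$ gives (3.1) on the tori $2^j\Lambda$, with $\eta=Ce^{-c2^j}$.

Equivalently, (3.1) holds on the given tori at level $0$ with $h=8^j$. At this field the error in (3.3) is $O(4^{-j})$. Use Step 1 to lower $h$ to $0$. Letting first $(\varepsilon,a)\to0$ and then $j\to\infty$ proves the first assertion.

**Step 4: The twists.** Let $\mathsf s$ be the sign of the average of $\phi$ over a slice orthogonal to direction $i$, and let $Y=T_{L_i/2}$. Since $\Sigma$ commutes with $Y$ and anticommutes with $\mathsf s$, we have $\operatorname{Tr}(\mathsf sY\mathsf sY\Sigma)=0$. Hence

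$$Z^{(i)}=\operatorname{Tr}\big((Y-\mathsf sY\mathsf s)Y\Sigma\big)\le\|Y-\mathsf sY\mathsf s\|_{HS}\|Y\|_{HS}.$$

This says that $\tau_i^2\le2(1-\mathbb E[\mathsf s\mathsf s'])$, where $\mathsf s'$ is the sign on the opposite slice. By (1.3), both slice averages are $X+O(\varepsilon)$ in $L^2$. By Lemma 2.3, $|X|\to v$. So $\tau_i\to0$. ∎

**From now on $\sigma=-\frac12$ and $h=0$, and $\varepsilon$ and $a$ are small.**

On the spatial torus $(\mathbb R/L\mathbb Z)^2$, define $H_L\ge0$ by $e^{-\beta H_L}=T_\beta/\|T_\beta\|$, *restricted to even functions*. Let $\Omega$ be its ground state, and put

$$w_L(\beta)=L^{-2}\log\operatorname{Tr}e^{-\beta H_L}.$$

**Corollary 3.3.** *There is a dyadic $L_*$ with the following properties.*

*(i) Let $\ell\ge L_*$, let two sides lie in $[\ell,25\ell]$, and let $\beta\ge\ell/10$. In each sector, $T_\beta$ divided by its top eigenvalue differs from a rank one projection by at most $Ce^{-c\beta}$ in trace norm. In particular $H_L$ has a gap of at least $c$. If all three sides lie in $[\ell,25\ell]$, then $\tau_i\le Ce^{-c\ell}$.*

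*(ii) For dyadic $L$ and integers $\beta\in[L_*,L]$,*
$$|w_{2L}(\beta)-w_L(\beta)|\le Ce^{-cL},\qquad0\le w_L(\beta)\le Ce^{-c\beta}.$$

*Proof.* Take $\mathsf n=2$. Proposition 3.1 and (3.3) give flatness, with a small error, at one large dyadic scale. By Lemma 3.2(b), the model is $(L,e^{-cL})$-flat at all larger dyadic scales. Now (i) follows from Lemma 3.2(a) and (3.2).

For (ii), choose a dyadic $L'\in(\beta/2,\beta]$. Fix $L_0=\beta$ and take $I=\{1,2\}$. By Lemma 3.2(a) the model is $(L',Ce^{-cL'})$-flat. By Lemma 3.2(b) it is then $(L,e^{-c'L})$-flat for every dyadic $L\ge L'$, with $c'>0$ independent of $\beta$. So the even traces satisfy

$$\log Z^{\rm even}_{(\beta,2L,2L)}=4\log Z^{\rm even}_{(\beta,L,L)}+O(e^{-c'L}).$$

Taking $\beta=L$ and using (i), the ground state energies satisfy the same relation. Subtracting gives the first bound. The second holds for $L=L'$ by (i), and in general by telescoping. ∎

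### 3.2 Correlation Functions

Fix a smooth radial $g\ge0$ with $\int g=1$, $g(0)>0$ and support in $\{|x|\le\frac14\}$. On the lattice, normalise $g$ to have discrete integral one. For $x\in\mathbb Z^3$ let $g_x=g(\cdot-x)$, and define the *even* field

$$A_x=\frac{\phi(g_x)^2-v^2}{2v\varepsilon}=\psi(g_x)+\frac{\varepsilon}{2v}\psi(g_x)^2 .$$

Expectations of even functions agree with $\mathbb E^+$, so Proposition 2.1 applies to the moments of $A$.

A *local observable* is a translate of $A_0$, or of a fixed bounded continuous even function of finitely many $\phi(f)$ with $f\in C_c^\infty$. A *geometry of size $\ell$* is one of the following:

- a torus with sides in $[\ell,25\ell]$;
- the cylinder $\mathbb R\times(\mathbb R/\ell\mathbb Z)^2$, in the state $\Omega$;
- for bounded observables only, the skew torus with periods $\ell(1,7,0)$, $\ell(0,25,0)$ and $\ell(0,0,5)$.

**Lemma 3.4.** *Let $\ell\ge L_*$. Each moment of $A_x$ is bounded uniformly in $\varepsilon$, $a$ and $\ell$. Moreover:*

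*(i) Suppose that a product of local observables has support of diameter at most $\ell/2$. Then its expectation is the same in all geometries of size $\ell$, up to $O(e^{-c\ell})$. To compare the cube of side $\ell$ with the cylinder, only the extent in direction $0$ needs to be restricted.*

*(ii) On the cube, the joint cumulant of two, three or four local observables is $O(e^{-cD})$, where $D$ is the diameter of the set of their positions.*

*Proof.* First let $F$ be even, with $|F|\le1$, and supported in a slab. Normalise $\|T_\beta\|=1$. Then $F$ defines an operator $\hat F$ whose kernel is dominated by that of $T$, so $\|\hat F\|\le1$. If $\beta$ is the width of the complementary slab, then

$$Z\,\mathbb EF=2\operatorname{Tr}_{\rm even}(\hat FT_\beta)-\operatorname{Tr}(\Sigma\hat FT_\beta).$$

The last term is bounded by $Z^{(i)}$. So for $\beta\ge\ell/10$, Corollary 3.3 gives

$$\mathbb EF=\langle\Omega,\hat F\Omega\rangle+O(e^{-c\ell}).$$

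Changing one side at a time proves (i) for tori and the cylinder.

On the skew torus, a spatial translation is inserted in the trace. The top eigenvector of each sector is real and simple, so a translation by one lattice step multiplies it by $\pm1$. Integer translations consist of an even number of steps, and so fix it. This proves (i) for bounded observables.

For (ii), some direction splits the observables into two groups, separated by empty slabs of widths at least $\ell/10$ and $cD$. The first slab projects onto $\Omega$. The gap gives the decay across the second.

It remains to treat $A$. Its moments are at most $\ell^{C}$: use Proposition 2.1 if $25\ell\le\varepsilon^{-1/100}$, and Lemma 2.2 otherwise. The same holds on the cylinder, because reflection positivity gives

$$(\mathbb E_{\rm cyl}G)^2\le\mathbb E_{\rm cyl}[G\,\Theta G]\le3\,\mathbb E_{\rm cube}[G\,\Theta G]\le3\,\mathbb E_{\rm cube}G^2,$$

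where $\Theta$ is time reflection. Truncating $A$ at height $e^{c'\ell}$, with $c'$ small, now proves (i). Telescoping (i) over dyadic scales gives uniform moment bounds. Truncation at height $e^{c'D}$ then proves (ii). ∎

### 3.3 The Pure Phases

*Proof of Theorem 1.1, Part 1.* Lemma 3.4 and (1.3) pass to the limit $a\to0$. They show that $(\mu_L)$ is tight and that the expectations of $\cos\phi(f)$ converge. Hence $\mu_L$ converges to an even measure $\mu$. This measure is reflection positive, invariant under translations and lattice symmetries, and mixing on even functions.

The period lattice of the skew torus contains $\ell(4,3,0)$ and $\ell(3,-4,0)$. It is therefore the image of $5\ell\,\mathbb Z^3$ under a rotation by $\pm\arccos\frac45$. By Theorem A.2 and Lemma 3.4(i), $\mu$ is invariant under this rotation. The angle is an irrational multiple of $\pi$, so the rotation and the lattice symmetries generate a dense subgroup of $O(3)$. Thus $\mu$ is Euclidean invariant.

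Let $\int f=1$. By (1.3), the averages $\phi(r^{-3}f(\cdot/r))$ converge in $L^2(\mu)$, as $r\to\infty$, to a variable $\mathfrak m$ that does not depend on $f$. So $\mathfrak m$ is Euclidean invariant and measurable with respect to any half-space.

By mixing, $\mathfrak m^2$ is constant. Since $\phi(g)-\mathfrak m=O(\varepsilon)$ in $L^2$ and $\mathbb E\phi(g)^2=v^2+O(\varepsilon)$, we have $|\mathfrak m|=v+O(\varepsilon)$.

Set $\mu^\pm=\mu(\,\cdot\mid\pm\mathfrak m>0)$. These measures are Euclidean invariant and reflection positive. By (1.3), $\phi(f)-\mathfrak m\int f$ is sub-Gaussian with variance at most $\varepsilon^2\langle f,(-\Delta)^{-1}f\rangle$. This gives the growth condition of [OS75].

The map $F\mapsto F(\operatorname{sgn}(\mathfrak m)\phi)$ identifies $L^2(\mu^+)$ with the even part of $L^2(\mu)$. It respects half-spaces and Euclidean motions. Hence $\mu^\pm$ cluster. ∎

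The reconstruction theorem [OS75] now gives a Hilbert space $\mathcal H$, with a positive-energy representation of the Poincaré group. By the last identification, $\mathcal H$ is generated by *even* observables. By Corollary 3.3, its Hamiltonian $H$ has a gap.

## 4 The One-Particle Band

From here on $L$ is dyadic. Statements about $H_L$ are made for all sufficiently small $a$, depending on $\varepsilon$ and $L$. When $L\to\infty$, we let $a$ tend to zero fast enough.

Translations $U_x$, $x\in\mathbb Z^2$, decompose the complement of the vacuum into fibres. These are labelled by $P\in(-\pi,\pi]^2$, with $P\in\frac{2\pi}L\mathbb Z^2$ in finite volume. We write $H(P)$ and $H_L(P)$ for the fibre Hamiltonians, and $P_L$ for the allowed momentum nearest to $P$.

By Poincaré covariance, $\Omega^\perp\cong L^2(\mathbb R^2)\otimes\mathfrak h$, with $M$ acting on $\mathfrak h$. Multiplicities of masses refer to $\mathfrak h$. Since $3<\pi$, for almost every $P$,

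$$H(P)\cong\sqrt{M^2+|P|^2}\quad\text{at energies below }3.\tag{4.1}$$

**Proposition 4.1.** *Let $0<\delta\le\frac1{100}$, and let $\varepsilon$ be small depending on $\delta$. The spectrum of $M$ in $(0,2-\delta]$ is one simple eigenvalue $m$, and $m\to1$ as $\varepsilon\to0$.*

*Put $\omega(k)=\sqrt{m^2+|k|^2}$. For large $L$ and $|k|\le2.1$, the operator $H_L(k)$ has an eigenvalue $\omega_L(k)=\omega(k)+O(L^{-10})$. Counting multiplicity, $H_L$ has no other eigenvalue in $(0,2-\delta]$.*

We need a way to count states and a way to pass to infinite volume. Let $N_L$ be the counting measure of the non-zero eigenvalues of $H_L$. Set

$$\nu_L=\frac1{L^2}\sum_{r\ge1}\frac{(-1)^{r-1}}rN_L^{*r},\qquad\nu^0(\chi)=\sum_{r\ge1}\frac1r\int_{\mathbb R^2}\chi(r\omega^0(k))\frac{dk}{(2\pi)^2},$$

where $\omega^0(k)=\sqrt{1+|k|^2}$. The first sum is locally finite because of the gap. For large $\beta$, its Laplace transform is $w_L(\beta)$.

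Let $\mathcal X_L$ be the class of smooth functions on $[0,\infty)$ that vanish on $[3,\infty)$ and satisfy $|\chi^{(r)}|\le C_rL^{r/4}$, for a fixed sequence $(C_r)$.

**Lemma 4.2.** *(a) Let $L$ exceed a constant independent of $\varepsilon$. For $\chi\in\mathcal X_L$ we have $|\nu_{2L}(\chi)-\nu_L(\chi)|\le CL^{-10}$.*

*(b) For fixed $L$, as $(\varepsilon,a)\to0$, $N_L$ converges vaguely to the counting measure of the free field of mass one. For fixed $\chi$, we have $\nu_L(\chi)\to\nu^0(\chi)$ as $\varepsilon\to0$ and $L\to\infty$ jointly.*

*Proof.* (a) Let $\beta=\lceil C_0\log L\rceil$ with $C_0$ large. By Corollary 3.3(ii), $\int u^\beta dN_{L'}\le\frac12$ for $L'\in\{L,2L\}$. Hence $\int u^\beta d|\nu_{L'}|\le1$.

The function $u^{-\beta}\chi$ vanishes for $u\le e^{-3}$, and its $C^r$ norm is at most $C_r'L^{3C_0+r/4}$. By (P1) with $r$ large, there is a polynomial $Q$ of degree at most $\sqrt L$ with

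$$|\chi-u^\beta Q|\le CL^{-10}u^\beta .$$

By (P2) and Corollary 3.3(ii),

$$|(\nu_{2L}-\nu_L)(u^\beta Q)|\le L^CC^{\sqrt L}e^{-cL}.$$

Together these bounds prove (a).

(b) The combination $w_L(\beta)-\frac\beta{\beta'}w_L(\beta')$ does not depend on the normalisation of the energy. By Proposition 3.1 it converges to its free value. Let $\beta'\to\infty$ and use Corollary 3.3(i). Then $w_L(\beta)$ converges to its free value for every integer $\beta\ge L_*$.

So all moments of the measure $u^{L_*}N_L$ on $[0,1]$ converge, which gives the first claim. For the free field, $\nu_L(\chi)$ is a Riemann sum for $\nu^0(\chi)$. The second claim now follows from (a). ∎

Let $F$ be a polynomial in local observables at positive times. Let $\rho^F_{L,k}$ be the spectral measure of the vector

$$L^{-1}\sum_xe^{ik\cdot x}U_x(F-\mathbb EF)\Omega .$$

Its Laplace transform at an integer time is a Fourier sum of covariances. By Lemma 3.4, $\rho^F_{L,k}$ converges weakly on $[0,1]$, uniformly in $k$. The limit $\rho^F_k$ is continuous in $k$. For almost every $k$, it is the spectral measure of $H(k)$ in the fibre component of $F$.

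For $F=A_{(1,0,0)}$ and times up to $\sqrt L$, the error in the Laplace transform is $O(e^{-cL})$. By (P1) and (P2),

$$\rho^A_{L,k}(\chi)=\rho_k^A(\chi)+O(L^{-20}),\tag{4.2}$$

uniformly in $\varepsilon$, in $k$, and in $\chi$ from a bounded subset of $C_c^\infty(0,3)$.

By Proposition 2.1 and Lemma 3.4, the covariance of $A$ converges to that of the smeared free field as $\varepsilon\to0$, with a summable majorant. Poisson summation then gives, uniformly in $k$,

$$\rho^A_k\to\sum_{p\in k+2\pi\mathbb Z^2}z^0(p)\,\delta_{\omega^0(p)},\qquad z^0=\frac{\gamma^2e^{-2\omega^0}}{2\omega^0},\qquad\gamma=\int g(x)e^{x_0}dx>0.\tag{4.3}$$

**Lemma 4.3.** *For almost every $P$ and every bounded open interval $I\subset(0,\infty)$,*

$$\operatorname{rank}1_I(H(P))\le\liminf_{L\to\infty}\operatorname{rank}1_I(H_L(P_L)).$$

*Proof.* Fix a countable family of observables that is total in $\mathcal H$ and contains all products of at most two $A$'s at positive times. Its fibre components are total in almost every fibre.

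Suppose that the left side is at least $r$. Then there are $0\le\chi\in C_c(I)$ and $r$ members of the family on which the matrix of $\chi(H(P))$ is positive definite. By polarisation, this matrix is the limit of its finite-volume versions. These are therefore eventually positive definite too. ∎

*Proof of Proposition 4.1.* Choose a large dyadic $L_1$, depending only on $\delta$, such that $\sum_{L\ge L_1}L^{-1/4}\le\delta/20$. Then take $\varepsilon$ small.

**Step 1: The gap is at least $1-\delta/10$.** By Lemma 4.2(b), $H_{L_1}$ has a gap of at least $1-\delta/20$.

Suppose that the gap $E$ of $H_{2L}$ lies more than $L^{-1/4}$ below that of $H_L$. Take $0\le\chi\in\mathcal X_L$ equal to one on $[0,E]$ and supported in $[0,E+L^{-1/4}]$. Since $L^{-1/4}<c\le E$, no convolution term contributes. So $\nu_L(\chi)=0$, while $\nu_{2L}(\chi)\ge(2L)^{-2}$. This contradicts Lemma 4.2(a).

The gap is thus at least $1-\delta/10$ for all $L\ge L_1$. It follows that $\nu_L=L^{-2}N_L$ below $2-\delta/5$.

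**Step 2: There is one mass shell.** By (4.1) and (4.3), $M$ has spectrum at some $m=1+o(1)$.

Let $E=2-\delta/4$. Combining (4.1), Lemma 4.3, Fatou's lemma and Lemma 4.2(b),

$$\frac1{4\pi}\operatorname{Tr}_{\mathfrak h}(E^2-M^2)_+\le\liminf_{L\to\infty}\frac{N_L((0,E))}{L^2}\le\frac{E^2-1}{4\pi}+o(1).$$

The mass $m$ alone exhausts the right side up to $o(1)$. So $m$ is a simple eigenvalue, and all other masses exceed $2-\delta/3$.

**Step 3: The shell is present in finite volume.** Let $|k|\le2.1$. By Step 2, $\omega(k)$ is the only point of the support of $\rho^A_k$ within distance $0.1$ of $\omega(k)$. By (4.3) it has weight at least $c$.

Let $\chi_0\ge0$ be a bump supported in $(-0.1,0.1)$ with $\chi_0(0)=1$. Apply (4.2) to $\chi_0(E-\omega(k))$ and to $\chi_0(E-\omega(k))(E-\omega(k))^2$. The first integral is at least $c/2$ and the second is $O(L^{-20})$. This produces the eigenvalue $\omega_L(k)$ for all $L\ge L_1$.

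**Step 4: There are no further states.** The measure $N'_L=N_L-\sum_{|k|\le2.1}\delta_{\omega_L(k)}$ takes non-negative integer values. For $\chi\in\mathcal X_L$ supported in $[0,2-\delta/2]$, Poisson summation gives

$$L^{-2}N'_L(\chi)=\nu_L(\chi)-\int\chi(\omega(k))\frac{dk}{(2\pi)^2}+O(L^{-9}).\tag{4.4}$$

At $L=L_1$, the right side is $O(L_1^{-9})+o(1)$ by Lemma 4.2. Hence $N'_{L_1}(\chi)<1$, and $N'_{L_1}$ vanishes on $[0,2-3\delta/4]$.

By (4.4) and Lemma 4.2(a),

$$N'_{2L}(\chi)=4N'_L(\chi)+O(L^{-7}).$$

So if $N'_L$ vanishes on $[0,E]$, then $N'_{2L}$ vanishes on $[0,E-L^{-1/4}]$. Induction completes the proof. ∎

## 5 The Spectrum near the Two-Particle Threshold

Fix $\delta=\frac1{100}$. For $|k|\le0.8$, let $z_L(k)$ be the weight of $\omega_L(k)$ in $\rho^A_{L,k}$. By Proposition 4.1, $z_L(k)=\rho_{L,k}^A(\chi)$ for one fixed smooth $\chi$.

The Fourier coefficient of this function at $x$ is $O(|x|^{-r})$ for every $r$. To see this, approximate $\chi$ by a polynomial of degree about $\sqrt{|x|}$ and use Lemma 3.4(ii). So $z_L$ has an extension that is bounded in $C^2$. By (4.3), it is uniformly close to $z^0>0$.

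For $|P|\le1$ define

$$H^0(k)=\omega(k)+\omega(P-k),\qquad\mathcal B_P=\{k:H^0(k)\le2.2\}.$$

Let $\ell_P$ be the $\ell^2$ space of functions on the allowed momenta in $\mathcal B_P$ that satisfy $f(k)=f(P-k)$. Put $\hat A(k)=L^{-1}\sum_xe^{ik\cdot x}(A_{(1,x)}-\mathbb EA)$ and

$$Wf=\sum_{k\in\mathcal B_P}\frac{f(k)}{\sqrt{2z_L(k)z_L(P-k)}}\,\hat A(k)\hat A(P-k)\,\Omega .$$

### 5.1 The Interaction Kernel

**Proposition 5.1.** *Let $\chi$ range over a bounded subset of $C_c^\infty(1.5,2.5)$, and let $L\ge1/\varepsilon$. On $\ell_P$,*

$$W^*\chi(H_L)W=\chi(H^0)+\mathcal V_\chi+O(L^{-10}),\qquad(\mathcal V_\chi f)(k)=L^{-2}\sum_{k'}\mathcal V_\chi(P;k,k')f(k').$$

*The kernel is $O(\varepsilon^2)$ in $C^2$ as a function of $(P,k,k')$. For a constant $\alpha$,*

$$\mathcal V_\chi(0;0,0)=\varepsilon^2\big(-3\chi'(2)+\alpha\chi(2)\big)+o(\varepsilon^2).$$

Here the high order of Proposition 2.1 is needed, because $\chi(H_L)$ depends on Euclidean correlations in an exponentially ill-conditioned way.

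*Proof.* Let $x=(x_1,\dots,x_4)$ be spatial points with $x_1=0$ and diameter $D$. Let $u_x(t)$ be the cumulant, on the cylinder, of

$$A_{(-1,x_1)},\quad A_{(-1,x_2)},\quad A_{(1+t,x_3)},\quad A_{(1+t,x_4)}.$$

It is the Laplace transform of a signed measure $\varrho_x$. This measure is a spectral measure minus two convolutions of spectral measures, so its total variation is at most $C$.

Expand $W^*e^{-tH_L}W$ into cumulants. The pairing within each side sits at energy $0$ and is removed by $\chi$. The other two pairings give $\rho^A_{L,k}*\rho^A_{L,P-k}$. By Proposition 4.1, only the product of the two one-particle atoms lies below $2.5$. It contributes $\chi(H^0)+O(L^{-10})$.

The remainder is $\mathcal V_\chi$. Its kernel is the Fourier sum of $\varrho_x(\chi)$, divided by

$$2\big(z_L(k)z_L(P-k)z_L(k')z_L(P-k')\big)^{1/2}.$$

Writing $z_0=z^0(0)$, it thus suffices to prove

$$\sum_x(1+D)^2|\varrho_x(\chi)|\le C\varepsilon^2,\qquad\sum_x\varrho_x(\chi)=\varepsilon^2\big(-6z_0^2\chi'(2)+\alpha'\chi(2)\big)+o(\varepsilon^2).\tag{5.1}$$

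**Step 1: Polynomial test functions.** The perturbation series of $u_x$ starts at order $\varepsilon^2$, where it consists of tree graphs. Let $u^T_x(t)$ be the sum of these trees on $\mathbb R^3$. Define a functional on polynomials by $\varrho_x^T(e^{-tE})=u_x^T(t)$.

Let $n$ be large and $D\le n^2$. Let $Q=\sum_{t\le n}q_tu^t$ satisfy $\sup_{[0,1]}|Q|\le1$. Let $G(\varepsilon)$ be the sum $\sum_tq_tu_x(t)$, computed on the cube of side $n^3$.

By Lemma 3.4(i) and (P2), for $L\ge n^3$,

$$G(\varepsilon)=\varrho_x(Q)+O(C^ne^{-cn^3}).$$

Hence $|G(\varepsilon)|\le C$ for *all* small $\varepsilon$.

For $\varepsilon\le n^{-300}$, apply Proposition 2.1 with $k=n$. It gives a polynomial $p$ of degree less than $n$, with $p(0)=p'(0)=0$, such that

$$|G(\varepsilon)-p(\varepsilon)|\le C^n\varepsilon^{n/2}.$$

So $|p|\le C$ on $[0,n^{-300}]$. By (P3), $|p''|\le Cn^{604}$ and $|p'''|\le Cn^{906}$ on this interval.

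As $a\to0$, the coefficient $\frac12p''(0)$ tends to $\varrho^T_x(Q)+O(C^ne^{-cn^3})$. For $\varepsilon\le n^{-300}$ we conclude that

$$|\varrho^T_x(Q)|\le Cn^{604},\qquad|\varrho_x(Q)-\varepsilon^2\varrho_x^T(Q)|\le C\varepsilon^3n^{906}+Ce^{-n}.\tag{5.2}$$

**Step 2: Smooth test functions.** Let $Q_n$ be the best approximations to $\chi$ of degree at most $n$. By (P1) and the first bound in (5.2), $\varrho_x^T(Q_n)$ converges faster than any power of $n$, for $n\ge\sqrt D$. Call the limit $\varrho^T_x(\chi)$.

Both $u_x(t)$ and $u^T_x(t)$ are $O(e^{-cD})$. Taking $n\approx\sqrt D$ therefore shows that $\varrho_x(\chi)$ and $\varrho_x^T(\chi)$ are $O((1+D)^{-r})$ for every $r$.

Now choose $n=\lceil\varepsilon^{-1/2000}\rceil$. Use this decay when $D>n^2$. Use (5.2) for the $O(n^{12})$ remaining $x$. We obtain

$$\sum_x(1+D)^2|\varrho_x(\chi)-\varepsilon^2\varrho^T_x(\chi)|=o(\varepsilon^2).$$

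This proves the first part of (5.1).

The same bounds show that $\varrho^T=\sum_x\varrho^T_x$ is a distribution supported in $u\in[0,1]$. Its moments are $U(t)=\sum_xu_x^T(t)$.

**Step 3: The tree graphs.** By Poisson summation, each line of a graph in $U(t)$ carries a spatial momentum in $2\pi\mathbb Z^2$. Its energy is therefore $1$ or at least $2\pi$. The momentum sums converge because $g$ is smooth.

Order the vertices in time. Each graph becomes a sum of terms $q(t)e^{-Et}$, with $q$ a polynomial. Here $E$ is the total energy of the lines that cross a time slice between the two pairs of points. So $E=1$, $E=2$ or $E\ge3$.

A factor $t$ at $E=2$ requires two different cuts of energy $2$. This happens only for four linear external legs of zero momentum, joined by one quartic vertex or by two cubic vertices.

Put $T=t+2$. Away from its end point, each such leg equals $\frac\gamma2e^{-|s|}$. By (2.1), the quartic vertex has weight $-6$, and a pair of cubic vertices has weight $36v^2=18$. The coefficients of $(\gamma/2)^4Te^{-2T}$ are as follows.

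- The quartic vertex gives $-6$.
- Each of the two exchange graphs gives $18\int\frac12e^{-|r|}dr=18$.
- The annihilation graph gives $18\cdot(-\frac13)=-6$, because
$$\int_{-T}^T(T-|r|)\,\tfrac12e^{2r-|r|}\,dr=\tfrac12e^T-\tfrac13T+O(1).$$

The total is $24$. Since $z_0=\gamma^2e^{-2}/2$,

$$U(t)=q(t)e^{-t}+(6z_0^2\,t+\alpha')e^{-2t}+O(e^{-2.9t}).$$

A distribution on $[0,1]$ whose moments are $O(e^{-2.9t})$ is supported in $\{E\ge2.9\}$. Hence $\varrho^T(\chi)=-6z_0^2\chi'(2)+\alpha'\chi(2)$. This completes the proof of (5.1). ∎

### 5.2 Completeness of the Two-Particle Vectors

Fix two smooth functions $\chi$ and $\tilde\chi$ with values in $[0,1]$:

- $\chi=1$ on $[1.9,2.1]$, with support in $(1.8,2.2)$;
- $\tilde\chi=1$ on $[1.7,2.3]$, with support in $(1.6,2.4)$.

Let $\widetilde W=\tilde\chi(H_L)W$, and let $\Pi$ be the orthogonal projection onto its range. Define

$$d_L(P)=\operatorname{Tr}\big((1-\Pi)\chi(H_L(P))\big)\ge0 .$$

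**Proposition 5.2.** *As $\varepsilon\to0$,*
$$\limsup_{L\to\infty}\,L^{-2}\sum_{|P|\le1}d_L(P)\longrightarrow0 .$$

*Proof.* By Proposition 5.1, $\widetilde W^*\widetilde W=1+\mathcal V_{\tilde\chi^2}+O(L^{-10})$. Each operator $\mathcal V$ has Hilbert–Schmidt norm $O(\varepsilon^2)$. Its trace against a bounded multiplication operator is also $O(\varepsilon^2)$. Therefore

$$\operatorname{Tr}\big(\Pi\chi(H_L)\big)=\operatorname{Tr}\big((\widetilde W^*\widetilde W)^{-1}W^*\chi(H_L)W\big)=\operatorname{Tr}_{\ell_P}\chi(H^0)+O(\varepsilon^2).$$

We have $H^0\ge\sqrt{4m^2+|P|^2}$, so $\chi(H^0)$ vanishes unless $|P|\le1$. Summing over $P$,

$$\sum_{|P|\le1}\operatorname{Tr}\big(\Pi\chi(H_L)\big)=\frac12\sum_{k,k'}\chi(\omega(k)+\omega(k'))+\frac12\sum_k\chi(2\omega(k))+O(\varepsilon^2L^2).\tag{5.3}$$

On the other hand, $N_L(\chi)=\frac12N_L^{*2}(\chi)+L^2\nu_L(\chi)$. Proposition 4.1 determines the first term up to $O(L^{-6})$. Lemma 4.2(b) determines the second. Hence

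$$N_L(\chi)=\frac12\sum_{k,k'}\chi(\omega(k)+\omega(k'))+\frac12\sum_k\chi(2\omega(k))+\sum_k\chi(\omega(k))+o(1)L^2.\tag{5.4}$$

The third sum is accounted for by the eigenvalues $\omega_L(k)$ with $1<|k|\le2.1$. These lie in fibres with $|P|>1$. Subtracting them and (5.3) from (5.4) proves the claim. ∎

### 5.3 Proof of the Main Result

*Proof of Theorem 1.1, Parts 2 and 3.* Fix a small $\eta>0$, and let $\varepsilon$ be small depending on $\eta$. For $|P|\le\eta$ and $0<B\le\eta$, set

$$E_P=\sqrt{4m^2+|P|^2},\qquad E=E_P-B,\qquad\mathcal K=H^0-E,\qquad q=k-P/2 .$$

On the convex set $\mathcal B_P$ we have

$$\mathcal K\ge B+c|q|^2,\qquad\mathcal K=B+(1+O(\eta))|q|^2+O(|q|^4).$$

We take $L$ large depending on $B$. Errors of norm $O(L^{-10})$ are then absorbed by $\varepsilon\mathcal K$, and we omit them.

**Step 1: The two-body form.** Let $\mathcal V_j$ be the operator of Proposition 5.1 for the function $\lambda\mapsto\tilde\chi(\lambda)^2(\lambda-E)^j$. Put $\mathcal J=H_L\widetilde W-\widetilde WH^0$. Then

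$$\widetilde W^*(H_L-E)\widetilde W=\mathcal K+\mathcal V_1,\qquad\mathcal J^*\mathcal J=\mathcal V_2-\mathcal K\mathcal V_1-\mathcal V_1\mathcal K+\mathcal K\mathcal V_0\mathcal K .$$

Let $\mathcal U$ stand for either $\mathcal V_1$ or $\mathcal V_1-25\mathcal J^*\mathcal J$. By Proposition 5.1, its kernel is $O(\varepsilon^2)$ in $C^2$ and equals $-(3+O(\eta))\varepsilon^2$ at $q=q'=0$. Moreover,

$$\mathcal U(q,q')=\mathcal U(q,0)+\mathcal U(0,q')-\mathcal U(0,0)+O(\varepsilon^2|q||q'|).$$

Put $s(f)=L^{-1}\sum_kf(k)$ and $y=L^{-1}\sum_k|q||f(k)|$. Then

$$\langle f,\mathcal Uf\rangle=\mathcal U(0,0)|s(f)|^2+O(\varepsilon^2)\big(|s(f)|\,y+y^2\big).$$

Since $y^2\le C\langle f,\mathcal Kf\rangle$, we obtain

$$\langle f,(\mathcal K+\mathcal U)f\rangle=(1+O(\varepsilon))\langle f,\mathcal Kf\rangle-(3+O(\eta))\varepsilon^2|s(f)|^2 .\tag{5.5}$$

By Cauchy–Schwarz, $|s(f)|^2\le I(B)\langle f,\mathcal Kf\rangle$, with equality for $f=1/\mathcal K$. Here

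$$I(B)=\frac1{L^2}\sum_{k\in\mathcal B_P}\frac1{\mathcal K(k)}=\frac{1+O(\eta)}{4\pi}\log\frac1B+O(1).$$

Define $B_\pm$ by $\varepsilon^2\log(1/B_\pm)=\frac{4\pi}3\pm C_1\eta$, with $C_1$ large. The form (5.5) has three properties.

- **(a)** For every $B$, it is non-negative on $\{s(f)=0\}$.
- **(b)** For $B=B_-$, it is non-negative on all of $\ell_P$.
- **(c)** For $B=B_+$ and $f=1/\mathcal K$, it is at most $-c'L^2$, with $c'>0$ independent of $L$.

**Step 2: At most one bound state.** Suppose that $d_L(P)\le\frac1{100}$. Consider the spectral subspace of $H_L(P)$ for energies above $1.5$. It contains the range of $\widetilde W$, and $H_L\ge1.9$ on it by Proposition 4.1.

Write a vector of this subspace as $\zeta=\widetilde Wf+\zeta^\perp$, with $\Pi\zeta^\perp=0$. At most a fraction $\frac1{100}$ of $\|\zeta^\perp\|^2$ lies at energies below $2.1$. Hence

$$\langle\zeta^\perp,(H_L-E)\zeta^\perp\rangle\ge\tfrac1{25}\|\zeta^\perp\|^2 .$$

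The cross term is $\langle\zeta^\perp,(H_L-E)\widetilde Wf\rangle=\langle\zeta^\perp,\mathcal Jf\rangle$. Completing the square,

$$\langle\zeta,(H_L-E)\zeta\rangle\ge\langle f,(\mathcal K+\mathcal V_1-25\mathcal J^*\mathcal J)f\rangle .$$

By (a), $H_L(P)$ has at most one eigenvalue in $(1.5,E_P-B)$. By (b), it has none in $(1.5,E_P-B_-)$.

By Proposition 5.2 and Fatou's lemma, the set of $P$ with $|P|<\eta$ and $\liminf_Ld_L(P_L)<\frac1{100}$ has positive measure. Choose $P$ in this set, outside the null sets of Section 4.

Apply Lemma 4.3, and recall that $B>0$ was arbitrary. We find that $1_{(1.5,E_P)}(H(P))$ has rank at most one. We also find that $H(P)$ has no spectrum in $(1.5,E_P-2B_-)$.

**Step 3: At least one bound state.** Take $B=B_+$ and $f=1/\mathcal K$, in the fibre $P_L$. Then

$$Wf=\sum_kb(k)\hat A(k)\hat A(P_L-k)\Omega ,$$

where $b$ converges, as $L\to\infty$, to a bounded Riemann integrable function on $(-\pi,\pi]^2$.

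By Lemma 3.4(ii), the part of any such vector orthogonal to $\Omega$ has squared norm at most $C\sum_k|b(k)|^2$. We may therefore replace $b$ by a fixed trigonometric polynomial $\sum_yb_ye^{ik\cdot y}$, while keeping (c) with $c'/2$ in place of $c'$.

The new vector is $L$ times the fibre component of the observable

$$F=\sum_yb_y\,(A_{(1,-y)}-\mathbb EA)(A_{(1,0)}-\mathbb EA).$$

Letting $L\to\infty$ gives

$$\int\tilde\chi(\lambda)^2(\lambda-E)\,\rho_P^F(d\lambda)<0 .$$

So $H(P)$ has spectrum in $(1.6,E_P-B_+)$.

**Step 4: Conclusion.** By (4.1), Proposition 4.1 and Steps 2 and 3, the spectrum of $M$ in $(m,2m)$ is a single simple eigenvalue $m_b$. This proves Part 2. Moreover,

$$B_+\le\sqrt{4m^2+|P|^2}-\sqrt{m_b^2+|P|^2}\le2B_- .$$

The middle expression is within a factor two of $2m-m_b$. Hence

$$\varepsilon^2\log(2m-m_b)=-\frac{4\pi}3+O(\eta)$$

for small $\varepsilon$. Since $\eta$ is arbitrary, and $m\to1$ by Proposition 4.1, Part 3 follows. ∎

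## Appendix A The Lattice $\Phi^4_3$ Dynamics

The measure $\mu_{\Lambda,a}$ is reversible for

$$\partial_t\phi=\Delta_a\phi-V'(\phi)-\mathfrak c\,\phi+\sqrt2\,\varepsilon\,\xi ,\tag{A.1}$$

where $\xi$ is space-time white noise on the lattice. As before, $\Psi$ is the time-one map of $\dot x=-V'(x)$.

### A.1 Local Solution Theory

The following is the lattice solution theory of Hairer and Matetski [HM18a, Sections 5 and 7], based on [Hai14], in the form used above.

**Proposition A.1.** *There is $L_\flat$ with the following property. For every $a$, and every torus with sides at least $L_\flat$, there is a function $\mathcal N\ge1$ of the noise with*

$$\mathbb P(\mathcal N>r)\le C|\Lambda|e^{-cr^2}.$$

*Let $\sigma,h,x$ range over a bounded subset of $\mathbb R$. Then there are $\delta,C>0$, independent of $a$ and $\Lambda$, such that the following holds. If $\varepsilon\in\mathbb C$ and a complex initial condition $\phi_0$ satisfy $|\varepsilon|\mathcal N+\|\phi_0-x\|\le\delta$, then (A.1) has a solution on $[0,1]$. It is holomorphic in $(\varepsilon,\phi_0)$, and*

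$$\|\phi_1-\Psi(x)\|\le C\big(|\varepsilon|\mathcal N+\|\phi_0-x\|\big).$$

*Proof.* We take two facts from [HM18a], both uniform in $a$. The norms of the renormalised discrete model have bounded moments. The solution of the abstract fixed point problem is locally Lipschitz in its data, for initial conditions in $\mathcal C^{-3/5}$.

Let $\mathcal N$ be the maximum of $1$ and the homogeneous model norm, in which a symbol with $n$ noises enters through the $n$-th root of its norm. We use its homogeneity and its Fernique estimate as in [KM24, Appendix B.1]; see also [HW15]. On a unit cube, the norm of such a symbol is a seminorm of a Wiener chaos of order at most $n$. Hypercontractivity therefore gives Gaussian tails for its $n$-th root.

The model is built from a compactly supported kernel. So its law on a unit cube does not depend on $\Lambda$ once the sides exceed some $L_\flat$. A union bound over cubes gives the stated tail.

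The model of $\xi/\mathcal N$ has bounded norm. Solve the fixed point problem over this model, with the noise symbol multiplied by $z=\varepsilon\mathcal N$. The reconstruction solves (A.1), except that the counterterms differ by bounded multiples of $\varepsilon^2$ and $\varepsilon^4$. These differences are absorbed into $\sigma$.

The fixed point map is a polynomial in $z$ and the unknown. It is controlled by multilinear estimates, which hold equally for complex values. All norms are suprema over $\mathbb R^3$, and the smooth part of the heat kernel is summable over unit cubes. Hence the constants do not depend on the periods.

At $z=0$ and $\phi_0=x$, the solution is the bounded, spatially constant solution of $\dot x=-V'(x)$. Local Lipschitz continuity, applied on finitely many time intervals, gives existence and the bound. Holomorphy holds because (A.1) is a finite system with polynomial coefficients. ∎

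### A.2 The Continuum Limit

**Theorem A.2.** *On each rectangular or skew torus of Section 3.2, the lattice measures converge weakly as $a\to0$. The limit is the unique invariant measure of the renormalised continuum equation. Rotating the period lattice rotates this measure.*

For the unit torus, the convergence is [HS22b, Theorem 2.2]. Its proof has three ingredients, and each is available on our tori.

- *Convergence of the dynamics* is [HM18a, Theorem 1.1]. As in Proposition A.1, the periods enter only through the smooth part of the heat kernel.
- *Uniqueness of the invariant measure* follows from [HM18b, HS22a]. These results allow constant-coefficient operators, and a linear change of variables reduces any flat torus to that case. For general closed three-manifolds, see [Bai23].
- *Tightness* on rectangular tori follows from Lemma 2.2, whose first bound holds for every regularity below $-\frac12$. On the skew torus, let $F\ge0$ be supported in a slab of width $\ell/2$, with $\ell$ dyadic. Then $\operatorname{Tr}(\hat FT_{\ell/2}U_x)\le\|\hat FT_{\ell/4}\|_{HS}\|T_{\ell/4}\|_{HS}$. By Corollary 3.3, the skew expectation of $F$ is at most $C(\mathbb EF^2)^{1/2}$, computed on the torus $(3\ell/2,25\ell,5\ell)$. This gives tightness there too.

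Finally, the continuum equation can be defined with a radial mollifier and with counterterms that do not depend on the periods [Hai14]. It is therefore rotation covariant, and so is its unique invariant measure.
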